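# Learning Mixtures of Trees: Local Signatures and Simultaneous Separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixtures of tree graphical models are a standard way to describe data whose dependence structure varies across subpopulations. Previous efficient algorithms for this model require rank, separation, or degree conditions. We show that for every fixed $k$, an arbitrary mixture of $k$ tree models with unknown and unrelated trees can be learned in total variation in polynomial time. More generally, a mixture of $k$ models of treewidth $t$ on $[q]^n$ is learned to accuracy $\varepsilon$ in time $(nq/\varepsilon)^{\mathrm{poly}(k,t)}$. The estimator is improper, and we prove that this is necessary unless $\mathsf{NP}=\mathsf{RP}$, already for three trees on a ternary alphabet. The algorithm first assembles a single model from an oracle for its local marginals. It then simulates this oracle from the mixture by attaching to each query a signature that depends on boundedly many coordinates.

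## 1 Introduction

A *graphical model* describes a joint distribution through a graph of conditional independence relations. Models on trees have been central to the subject since the work of Chow and Liu [CL68], because they can be fitted, evaluated, and sampled efficiently.

When a population is heterogeneous, however, one graph is rarely adequate: variables that interact directly in one subpopulation may be unrelated in another. This led Meilă and Jordan [MJ00] to study *mixtures of trees*, in which an unobserved label selects both the tree and its parameters.

### 1.1 Mixtures of trees and related work

A *treewidth-$t$ model* is a distribution on $[q]^n$ that is a product of nonnegative functions, each depending on one clique of a graph on $[n]$ of treewidth at most $t$. The case $t=1$ gives the *tree models*. We observe independent samples from
$$P=\sum_{r=1}^k w_rP_r, \tag{1}$$
where $P_r$ is a treewidth-$t$ model with graph $G_r$. Only $k$ and $t$ are known. The graphs may have unbounded degree and need not be related, so their union can have treewidth linear in $n$. The components may have zeros, and they may be arbitrarily close to each other. Since the components are then not identifiable, the goal is to estimate $P$ in total variation.

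Two special cases have efficient algorithms.

- **One component.** The Chow–Liu algorithm learns tree models with nearly optimal sample complexity [BGPV21, DP21]. Bounded treewidth is treated in [NB04, CG07].
- **Graphs without edges.** Feldman, O'Donnell, and Servedio [FOS08] learn mixtures of $k$ binary product distributions in time $(n/\varepsilon)^{O(k^3)}$. Chen and Moitra [CM19] improved the exponent to $O(k^2)$.

For mixtures with edges, Meilă and Jordan used the EM algorithm, which has no global guarantee. The first provable algorithm is due to Anandkumar, Hsu, Huang, and Kakade [AHHK12]. It requires $q>k$, quantitative rank conditions, and a variable that is independent of all others given the label. Gordon, Mazaheri, Rabani, and Schulman [GMRS23] identify mixtures of Bayesian networks given a known supergraph of bounded degree and separation conditions. The same authors recover graph structure under a faithfulness assumption [MGRS23]. Sood and Shah [SS26] treat two components with shared interactions and a structured, non-i.i.d. sequence of labels.

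These works recover parameters or graphs, which is impossible without assumptions. To our knowledge, no polynomial-time density estimator was known for arbitrary mixtures of even two tree models on $\{0,1\}^n$.

### 1.2 Major contributions

Our main result gives such an estimator for every fixed $k$ and $t$.

**Theorem 1.1** (Informal statement of Corollary 3.5). *Every mixture of $k$ treewidth-$t$ models on $[q]^n$ can be learned to total variation distance $\varepsilon$ with $(nq/\varepsilon)^{\mathrm{poly}(k,t)}$ samples and time.*

The bound involves no other property of the mixture. Besides trees, it covers Markov chains of order $t$ whose variables are ordered differently in each component.

The estimator can be evaluated and sampled efficiently, but it is not itself a mixture of $k$ models. The second result shows that this cannot be avoided.

**Theorem 1.2** (Informal statement of Theorem 4.1). *Let $k\ge3$. Unless $\mathsf{NP}=\mathsf{RP}$, no polynomial-time algorithm learns mixtures of $k$ tree models on $[3]^n$ and outputs a mixture of $k$ tree models.*

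### 1.3 Signatures and demixing of local queries

Our strategy comes from the work of Mao and Wu [MW20] on mixtures of permutations. A single permutation can be sorted from pairwise comparisons, but comparisons drawn from a mixture cannot be attributed to components. Mao and Wu query each comparison jointly with a small group of other comparisons, which serves as a signature for the component. They then simulate the resulting oracle from noisy samples. Following Liu and Moitra [LM18], their analysis conditions on an event that makes blocks independent and uses test functions that cancel unwanted components.

We follow the same plan, with local marginals in place of comparisons. For a component $r$, we seek a function $h$ of boundedly many coordinates such that
$$\sum_{y\in E}h(y)P(y)\approx P_r(E)\quad\text{for all local events }E.$$
After discretization there are polynomially many such functions, so all of them can be tried. There are two obstacles.

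First, a signature need not exist. For example, two product distributions that differ in one coordinate cannot be recovered from their mixture. They do become equal once that coordinate is fixed, so we look for signatures only after conditioning on a bounded set of coordinates.

Second, the signature must be independent of the query in *every* component. In a graph of bounded degree one would condition on the neighbors of the signature, but here there may be too many. We instead construct several signatures and one set that separates them in all $k$ graphs at once. Each query interferes with a minority of the signatures, and the median answer is correct.

### 1.4 Comparison with mixtures of product distributions

The linear algebra behind our signatures is taken from the product case. A basis of maximum volume, or barycentric spanner [AK08], is used in [FOS08, CM19]. Chen and Moitra also condition on coordinates when a suitable basis does not exist.

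Two features of that setting are lost here. In a product distribution, conditioning on one coordinate leaves the others unchanged, whereas in a tree it can alter every marginal. Moreover, the algorithm of [FOS08] is proper, which Theorem 1.2 rules out for trees.

Lower bounds do carry over. For sufficiently small $\varepsilon=\varepsilon(k)$, a statistical query algorithm for mixtures of $k$ product distributions needs $n^{\Omega(\sqrt k)}$ queries or tolerance $n^{-\Omega(\sqrt k)}$ [CM19]. Our algorithm uses the data only to estimate probabilities of events. For algorithms of this kind, the exponent in Theorem 1.1 must therefore grow polynomially in $k$.

### 1.5 Relation to Alon's work on piercing numbers

Alon [Alo02] considered families of subgraphs, each with few connected components, in a graph of bounded treewidth. He showed that such a family either has many disjoint members or is met by a small set of vertices. We adapt his duality argument to $k$ graphs on one vertex set.

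To iterate it, we need to enlarge any small set so that every remaining connected piece, in each of the $k$ graphs, has few neighbors. For one graph this is familiar from protrusion decompositions [BFL+16]. For several graphs, repairing one may damage another. Lemma 6.4 shows that the repairs terminate at a logarithmic cost, which keeps our exponent polynomial.

### 1.6 Organization

Section 2 studies a single model given by an oracle. Section 3 simulates the oracle from the mixture and presents the main algorithm. Section 4 treats proper learning, and Section 5 discusses remaining questions. The proofs are in Section 6.

### 1.7 Notation

Throughout, $q\ge2$, $t\ge1$, and
$$\omega\triangleq t+1,\qquad u\triangleq3\omega+3,\qquad m\triangleq2ku+1.$$
We write $\|\cdot\|$ for the $\ell_1$ norm, so $\mathsf{TV}(Q,Q')=\frac12\|Q-Q'\|$. For a function $f$ on $[q]^n$ and a set $T\subset[q]^n$, let $f(T)\triangleq\sum_{y\in T}f(y)$.

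A *subcube* is a set $E=\{y\in[q]^n:y_A=a\}$. We write $A(E)$ for $A$ and call $|A|$ the *order* of $E$. Let $[x_S]\triangleq\{y:y_S=x_S\}$, with the brackets omitted inside probabilities. Marginals and conditional kernels are denoted by $Q_A$ and $Q_{A|B}$. Kernels are taken to be uniform on conditions of probability zero.

To avoid confusion with mixture components, we call the connected components of a graph its *pieces*. We use two standard facts [Lau96, Gol04].

- If $Q$ factorizes over $G$, then given the coordinates in $S$, the pieces of $G-S$ are mutually independent.
- By adding edges, a graph of treewidth at most $t$ can be made chordal with cliques of size at most $\omega$.

Running times count arithmetic operations and random draws on rationals of polynomial bit length.

## 2 Assembling a single model from local marginals

We first consider one model, accessed only through its marginals of order $u$.

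**Definition 2.1** (Marginal oracle). A *$\tau$-accurate marginal oracle* for a distribution $Q$ returns, for each subcube $E$ of order at most $u$, a number within $\tau$ of $Q(E)$.

**Theorem 2.2.** *There is a deterministic algorithm* `Assemble` *that takes $\tau$ and arbitrary oracle answers, runs in time $(nq)^{O(t)}$, and returns a distribution $\widehat Q$ that can be evaluated and sampled in time $(nq)^{O(t)}$. If the oracle is $\tau$-accurate for a treewidth-$t$ model $Q$, then*
$$\|\widehat Q-Q\|\le400\,\omega q^un^3\tau.$$

For trees, the Chow–Liu algorithm could play this role. For general $t$, we combine the local independence tests of Chechetka and Guestrin [CG07] with the separator recursion of Robertson and Seymour [RS95]. We include a proof because we need a guarantee from approximate marginals alone, with no condition on $Q$.

## 3 Mixtures of bounded-treewidth models

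We now return to the mixture (1). Algorithm 1 simulates many marginal oracles and passes each to `Assemble`. Algorithm 2 combines the resulting candidates into one estimator.

### 3.1 Local signatures

**Definition 3.1** (Signature). A *signature of order $\ell$ and height $D$* is a function $h=\sum_{i=1}^kd_i\mathbf 1_{C_i}$, where each $C_i$ is a subcube of order at most $\ell$ and $|d_i|\le D$. Its *response* to a subcube $E$ is
$$P(h;E)\triangleq\sum_{i=1}^kd_i\,P(C_i\cap E).$$

Responses are linear combinations of low-order marginals of $P$, so they can be estimated from samples. The following theorem is the main technical result.

**Theorem 3.2.** *There is an explicit integer $\ell=\ell(k,t)\le\mathrm{poly}(k,t)$ with the following property. Suppose that $P_1,\dots,P_k$ are strictly positive, and let $0<\alpha\le(2k)^{-k}$. For every $x\in[q]^n$, there are sets $H\subset S\subset[n]$ with $|S|\le\ell$ such that, for each $r$ with $w_rP_r(x_S)\ge\alpha$, there are signatures $h_1,\dots,h_m$ of order $\ell$ and height $\alpha^{-5}$ satisfying*
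$$\Big|\operatorname*{median}_{j\in[m]}P(h_j;E)-P_r(E\mid x_H)\Big|\le2k\alpha \tag{2}$$
*for every subcube $E$ of order at most $u$.*

The order $\ell$ depends on neither $n$ nor $\alpha$. We can therefore choose $\alpha$ small enough to absorb a sum over all subcubes of order $\ell$. Positivity only ensures that the conditional probabilities are defined, and it is removed in Corollary 3.5.

### 3.2 The subroutine

Let $0<\varepsilon\le1/2$, and assume without loss of generality that $1/\varepsilon$ is an integer. Let $\mathcal C$ be the family of subcubes of order at most $\ell$, and set
$$J\triangleq(2nq)^\ell\ge|\mathcal C|,\qquad\beta\triangleq\frac{\varepsilon}{16kJ^2},\qquad\alpha\triangleq\frac{\beta}{1600\,k(2k)^k\,\omega q^un^3}. \tag{3}$$

> **Algorithm 1** (`ListCandidates`)
>
> **Input:** the empirical distribution $\widetilde P$ of $N$ samples.
>
> 1. Enumerate all $m$-tuples $(h_1,\dots,h_m)$ of signatures of order $\ell$ and height $\alpha^{-5}$ with coefficients in $\alpha\mathbb Z$.
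> 2. For each tuple, run `Assemble` with $\tau=4k\alpha$ and the oracle $E\mapsto\operatorname{median}_j\widetilde P(h_j;E)$. Let $\mathcal Q$ be the list of outputs.
> 3. Return the list $\mathcal F$ of all $f=\sum_{r=1}^ka_rQ_r$ with $Q_r\in\mathcal Q$, $a_r\in\beta\mathbb Z_{\ge0}$, and $\sum_ra_r\le1$.

**Proposition 3.3.** *Suppose that $P_1,\dots,P_k$ are strictly positive and that $|\widetilde P(C)-P(C)|\le\alpha^6$ for every subcube $C$ of order at most $\ell+u$. Then every $x\in[q]^n$ lies in some $C\in\mathcal C$ for which some $f\in\mathcal F$ satisfies $\|(f-P)\mathbf 1_C\|\le2k\beta$.*

### 3.3 Learning the mixture

Proposition 3.3 does not provide a single candidate that is accurate everywhere, and it does not say on which subcubes an accurate candidate exists. We use a local version of the Scheffé test [DL01], in which each candidate is compared with the others on overlaps.

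> **Algorithm 2** (`Patch`)
>
> **Input:** $\mathcal F$, a tolerance $\gamma$, and fresh samples from $P$.
>
> 1. For all $(C,f),(C',f')\in\mathcal C\times\mathcal F$, let $T^+=C\cap C'\cap\{f>f'\}$ and $T^-=C\cap C'\cap\{f\le f'\}$. Estimate $(f-P)(T^\pm)$ to within $\gamma$ by sampling.
> 2. Keep $(C,f)$ if these estimates are at most $2\gamma$ in absolute value for every $(C',f')$.
> 3. Choose one kept pair for each subcube that has one, and list them as $(C_1,f_1),\dots,(C_s,f_s)$.
> 4. Return $g$, where $g(y)=f_i(y)$ for the first $i$ with $y\in C_i$, and $g(y)=0$ if there is no such $i$.

**Proposition 3.4.** *Suppose that every point lies in some $C\in\mathcal C$ for which some $f\in\mathcal F$ satisfies $\|(f-P)\mathbf 1_C\|\le\gamma$. If all estimates in Step 1 are within $\gamma$, then $\|g-P\|\le8J^2\gamma$.*

**Corollary 3.5.** *Let $P$ be any mixture of $k$ treewidth-$t$ models on $[q]^n$, and let $\varepsilon,\delta\in(0,1/2]$. Algorithms 1 and 2, with $\gamma=2k\beta$, use $(nq/\varepsilon)^{\mathrm{poly}(k,t)}\log(1/\delta)$ samples and time. With probability at least $1-\delta$, they return $g\ge0$ such that*
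$$\|g-P\|\le\varepsilon,\qquad\text{and hence}\qquad\mathsf{TV}(g/\|g\|,P)\le\varepsilon.$$
*On this event, $g$ can be evaluated, and $g/\|g\|$ sampled, in expected time $(nq/\varepsilon)^{\mathrm{poly}(k,t)}$.*

*Proof.* By (3), we have $1/\alpha\le(nq/\varepsilon)^{O(\ell)}$. Moreover, $|\mathcal Q|\le(3J\alpha^{-6})^{km}$ and $|\mathcal F|\le(2|\mathcal Q|/\beta)^k$. Each member of $\mathcal Q$ can be evaluated and sampled by Theorem 2.2. By Hoeffding's inequality and a union bound, all the estimates required by Propositions 3.3 and 3.4 hold with probability at least $1-\delta$ within the stated resources. For strictly positive components, these propositions give $\|g-P\|\le16kJ^2\beta=\varepsilon$.

In general, add $\kappa>0$ to every factor of every component and renormalize each component. The resulting mixture $P^\kappa$ has strictly positive components, and $\Delta_\kappa\triangleq\|P^\kappa-P\|\to0$ as $\kappa\to0$. Neither the algorithm nor its total sample size $N'$ depends on $\kappa$. On samples from $P$, it therefore achieves $\|g-P\|\le\varepsilon+\Delta_\kappa$ with probability at least $1-\delta-N'\Delta_\kappa$. Now let $\kappa\to0$.

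Evaluation of $g$ is immediate. To sample, choose $i\in[s]$ uniformly and draw $y$ from the sub-probability distribution $f_i$. Accept if a point is drawn and $C_i$ is the first subcube containing it. Each trial outputs $y$ with probability $g(y)/s$, so it succeeds with probability at least $1/(2J)$. ∎

## 4 Hardness of proper learning

On each subcube of its list, our estimator uses a combination of $k$ models, but the combination changes from one subcube to the next. Finding one combination of trees that works everywhere is as hard as coloring a graph.

**Theorem 4.1.** *Fix $k'\ge k\ge3$. Suppose that an algorithm, given samples from any mixture of $k$ tree models on $[3]^n$, runs in time $\mathrm{poly}(n,1/\varepsilon)$ and with probability at least $2/3$ outputs a mixture of at most $k'$ tree models within total variation distance $\varepsilon$. Then $k$-colorable graphs can be properly $k'$-colored in randomized polynomial time. In particular, such an algorithm with $k'=k$ implies $\mathsf{NP}=\mathsf{RP}$.*

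A recent preprint [Ope26] asserts that properly coloring a $3$-colorable graph with any fixed number of colors is NP-hard. Given that result, Theorem 4.1 rules out every constant $k'$. We do not use it elsewhere.

## 5 Discussion

We have shown that mixtures of a fixed number of trees, or of models of bounded treewidth, can be learned in polynomial time without further assumptions. The algorithm is not practical. Our choices of parameters give the exponent $\widetilde O(k^{26}t^{11})$, which we have not optimized, and the correct polynomial is unknown. The sample size is also far above the number of parameters.

Theorem 4.1 leaves proper learning open for two components and for binary alphabets. It would also be interesting to handle distributions that are only close to a mixture of trees. Signatures have polynomially large height, so our analysis tolerates only polynomially small misspecification.

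## 6 Proofs

### 6.1 A basic fact about separators

The following lemma is standard; see, for example, [Alo02] for the same type of argument.

**Lemma 6.1.** *Let $G$ be a graph on $[n]$ of treewidth at most $t$, let $\nu$ be a nonnegative weight on its vertices, and let $p\ge0$ be an integer. There is a set $Z$ with $|Z|\le p\omega$ such that every piece of $G-Z$ has weight at most $\theta\triangleq\nu([n])/(p+1)$.*

*Proof.* Root a tree decomposition with bags of size at most $\omega$. While the remaining vertices weigh more than $\theta$, choose a lowest node such that the remaining vertices in the bags at or below it weigh more than $\theta$. Add its bag to $Z$ and delete all these vertices.

A newly deleted vertex outside that bag occurs only in the subtree of one child, and all its neighbors occur in that subtree. Its piece in $G-Z$ thus consists of newly deleted vertices of that subtree, and weighs at most $\theta$. The vertices that are never deleted weigh at most $\theta$ in total. Each round deletes weight greater than $\theta$, so there are at most $p$ rounds. ∎

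### 6.2 Proof of Theorem 2.2

For distributions $R,R'$ and disjoint sets $A,B$, the triangle inequality through $R'_{A\cup B}$ gives
$$\|R_BR_{A|B}-R_BR'_{A|B}\|\le2\|R-R'\|. \tag{4}$$

For each set $F$ with $|F|\le u$, the algorithm computes a distribution $\widetilde Q^F$ on $[q]^F$ closest in $\ell_1$ to the oracle's table. Assume that the oracle is $\tau$-accurate for $Q$, which factorizes over a chordal graph $G$ with cliques of size at most $\omega$. Then
$$\|\widetilde Q^F-Q_F\|\le\xi\triangleq2q^u\tau.$$

#### 6.2.1 Approximately independent partitions

For disjoint sets $A,B,Z$, define
$$\mathsf{dep}(A,B\mid Z)\triangleq\|Q_{A\cup B\cup Z}-Q_{A\cup Z}Q_{B|Z}\|.$$
If $|A\cup B\cup Z|\le u$, then by (4), the plug-in estimate of this quantity from $\widetilde Q^{A\cup B\cup Z}$ has error at most $4\xi$.

Fix $Z$ with $|Z|\le\omega+1$. Call $F\subset[n]\setminus Z$ *linked* if $2\le|F|\le\omega$ and the estimate of $\mathsf{dep}(A,B\mid Z)$ exceeds $4\xi$ for every partition of $F$ into nonempty sets $A,B$. Let $\Pi_Z$ be the finest partition of $[n]\setminus Z$ in which each linked set lies within one part. A set that meets two pieces of $G-Z$ has a partition with $\mathsf{dep}=0$, so it is not linked. Hence each part of $\Pi_Z$ lies within a piece of $G-Z$.

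**Lemma 6.2.** *There is a distribution $Q'$ with $\|Q-Q'\|\le\Delta\triangleq48n\omega\xi$ under which the parts of $\Pi_Z$ are mutually independent given the coordinates in $Z$.*

*Proof.* Let $F\subset[n]\setminus Z$ have size at most $\omega$. Split $F$ repeatedly along partitions whose estimate is at most $4\xi$, until only singletons and linked sets remain. There are fewer than $\omega$ splits, each with true $\mathsf{dep}$ at most $8\xi$. Thus $Q_{F\cup Z}$ is within $8\omega\xi$ of a distribution that has the same marginal on $Z$ and makes the final sets conditionally independent. Each final set lies within one part. Comparing the joint law and its two conditional factors, we obtain
$$\mathsf{dep}(F\cap K,F\setminus K\mid Z)\le24\omega\xi\qquad\text{for every }K\in\Pi_Z. \tag{5}$$

Since $G-Z$ is chordal, its vertices can be ordered so that the earlier neighbors $\mathrm{pa}(v)$ of each $v$ form a clique that separates $v$ from the other earlier vertices. Hence $Q=Q_Z\prod_vQ_{v|\mathrm{pa}(v)\cup Z}$. Let $A_v$ consist of the elements of $\mathrm{pa}(v)$ in the same part as $v$, and let $B_v\triangleq\mathrm{pa}(v)\setminus A_v$. The distribution
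$$Q'\triangleq Q_Z\prod_vQ_{v|A_v\cup Z}$$
has the required independence. Replace the kernels of $Q$ by those of $Q'$ one at a time, starting from the last vertex. The replacement at $v$ costs
$$\|Q_{\{v\}\cup\mathrm{pa}(v)\cup Z}-Q_{\mathrm{pa}(v)\cup Z}Q_{v|A_v\cup Z}\|\le\mathsf{dep}(A_v\cup\{v\},B_v\mid Z)+\mathsf{dep}(A_v,B_v\mid Z).$$
By (5), this is at most $48\omega\xi$. ∎

#### 6.2.2 The recursion

For disjoint sets $V\ne\varnothing$ and $W$ with $|W|\le2\omega+2$, we define a procedure $\mathsf{Gen}(V,W)$. It receives values on $W$ and generates values on $V$.

1. Find $Z$ with $|Z|\le\omega+1$ and $Z\cap V\ne\varnothing$ such that each part of $\Pi_Z$ contains at most $\omega+1$ elements of $W$.
2. Draw values on $Z\setminus W$ from $\widetilde Q^{W\cup Z}$, conditionally on the values on $W$. Output those on $Z\cap V$. The others are auxiliary.
3. For each $K\in\Pi_Z$ that meets $V$, independently call $\mathsf{Gen}(V_K,W_K)$, where $V_K\triangleq K\cap V$ and $W_K\triangleq Z\cup(K\cap W)$.

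Note that $|W\cup Z|\le u$ and $|W_K|\le2\omega+2$. For an accurate oracle, Step 1 succeeds: apply Lemma 6.1 with $p=1$ and the counting weight on $W$, and add one vertex of $V$.

The tree of calls does not depend on the generated values. Each call outputs a new coordinate, so there are at most $n$ calls. `Assemble` builds this tree by exhaustive search and returns the law $\widehat Q$ of $\mathsf{Gen}([n],\varnothing)$. If Step 1 ever fails, it returns the uniform distribution. The values on the sets $W\cup Z$ form a Markov process on the tree of calls, with at most $q^u$ states per node. Hence $\widehat Q$ can be sampled directly and evaluated by the sum-product algorithm.

It remains to bound $\mathsf{err}(V,W)\triangleq\|Q_W\,\mathsf{Gen}(V,W)-Q_{W\cup V}\|$. The distribution in Lemma 6.2 satisfies $Q'_{W\cup Z\cup V}=Q'_{W\cup Z}\prod_KQ'_{V_K|W_K}$. On the right side, replace each kernel by that of $Q$ using (4), and then replace the marginal. This gives
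$$\Big\|Q_{W\cup Z\cup V}-Q_{W\cup Z}\prod_KQ_{V_K|W_K}\Big\|\le(2n+2)\Delta.$$
Replacing $Q_{V_K|W_K}$ by the recursive call costs $\mathsf{err}(V_K,W_K)$. Using the estimated kernel in Step 2 costs at most $2\xi$, by (4). After marginalizing the auxiliary values,
$$\mathsf{err}(V,W)\le2\xi+(2n+2)\Delta+\sum_K\mathsf{err}(V_K,W_K).$$
Summing over the calls yields $\|\widehat Q-Q\|\le194\,\omega n^3\xi\le400\,\omega q^un^3\tau$. ∎

### 6.3 Simultaneous separators

Call $S\subset[n]$ *$b$-closed* if, for every $r\in[k]$, every piece of $G_r-S$ has at most $b$ neighbors in $G_r$.

The union of a $b$-closed set $S$ and a $b'$-closed set $S'$ is $(b+b')$-closed. Indeed, a piece $K$ of $G_r-(S\cup S')$ lies in a piece of $G_r-S$, and the neighbors of $K$ in $S$ are neighbors of that larger piece. The same holds for $S'$.

**Lemma 6.4.** *Every set $Z$ with $|Z|\le L$, where $L\ge1$, is contained in a set $\mathrm{cl}(Z)$ of size at most $2|Z|$ that is $2k\omega\log_2(2L)$-closed.*

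*Proof.* Let $Z_0\triangleq Z$. Given $Z_i$, apply Lemma 6.1 to each $G_r$, with the counting weight on $Z_i$ and $p=\lfloor|Z_i|/(2k\omega)\rfloor$. Let $Z_{i+1}$ be the union of the $k$ separators. Then $|Z_{i+1}|\le|Z_i|/2$, and each piece of each $G_r-Z_{i+1}$ contains at most $2k\omega$ elements of $Z_i$. At most $\log_2(2L)$ of the sets $Z_i$ are nonempty, and their union $\mathrm{cl}(Z)$ has size at most $2|Z|$.

Let $K$ be a piece of $G_r-\mathrm{cl}(Z)$. Each neighbor of $K$ belongs to $Z_i\setminus Z_{i+1}$ for some $i$. It then lies in the piece of $G_r-Z_{i+1}$ that contains $K$. So each $i$ accounts for at most $2k\omega$ neighbors. ∎

### 6.4 Proof of Theorem 3.2

Let $M\triangleq km$. For a power of two $L$, put
$$b\triangleq10k^3\omega\log_2(2L),\qquad c\triangleq2k^2ub,$$
and choose the least such $L$ with
$$L\ge4M^3k^5\omega^2uc^2. \tag{6}$$
Since $c$ grows only logarithmically in $L$, we have $L=\widetilde O(k^{21}t^{10})$. Set $\ell\triangleq11k^2L$. None of these quantities depends on $\alpha$. Finally, let $\eta\triangleq\alpha^4$ and $\Lambda\triangleq\alpha^{-1/k}$, and fix $x\in[q]^n$.

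A *probe* is a pair $(E,B)$, where $E$ is a subcube of order at most $u$ and $B\subset[n]\setminus A(E)$ has size at most $kub$. We associate three objects with it.

- Its *vector* is $(P_r(E\mid x_B))_{r\in[k]}\in[0,1]^k$.
- Its *footprint* is $A(E)\cup B$.
- Its *territory* is the union, over $r\in[k]$, of the pieces of $G_r-B$ that meet $A(E)$.

If a set $Z$ misses the territory, then $B$ separates $A(E)$ from $Z\setminus B$ in every graph. Therefore
$$P_r(E\mid x_{B\cup Z})=P_r(E\mid x_B)\qquad\text{for all }r\in[k]. \tag{7}$$
We also introduce $k$ *dummy probes*. Their vectors are $\eta e_1,\dots,\eta e_k$, and their footprints and territories are empty.

Let $\mathcal V(Z)$ be the set of vectors of probes, including dummies, whose territory misses $Z$. Let $\mathrm{vol}(Z)$ be the largest absolute determinant of $k$ vectors from $\mathcal V(Z)$. This quantity is nonincreasing in $Z$. By the dummies and Hadamard's inequality,
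$$\alpha^{4k}\le\mathrm{vol}(Z)\le k^{k/2}\le1/\alpha. \tag{8}$$

**Step 1: conditioning until the volume is stable.** Start with $H_0=\varnothing$. As long as some $Z$ with $|Z|\le L$ satisfies $\mathrm{vol}(H_0\cup Z)<\mathrm{vol}(H_0)/\Lambda$, replace $H_0$ by $H_0\cup\mathrm{cl}(Z)$. After $T\ge1$ replacements, (8) gives $\alpha^{4k}<\alpha^{T/k-1}$, so $T<5k^2$. From now on, $H_0$ denotes the final set.

A *frame* is a $k$-tuple of probes whose territories miss $H_0$ and whose vectors have absolute determinant at least $\mathrm{vol}(H_0)/\Lambda$. Its footprint and territory are the unions of those of its probes. The footprint has size at most $k(u+kub)\le c$. The territory is a union of at most $k^2u$ sets, each connected in one of the graphs.

Because the process has stopped, *every set of size at most $L$ is missed by the territory of some frame.*

**Step 2: finding many separated frames.** Let $\nu$ be a probability distribution on $[n]$. Apply Lemma 6.1 to each $G_r$ with $p=\lfloor L/(k\omega)\rfloor$. The union of the separators has size at most $L$, so the territory of some frame misses it. Each of the connected sets that form this territory has weight at most $k\omega/L$. The territory therefore has weight at most
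$$\theta\triangleq k^3u\omega/L.$$
There are finitely many frames, and $\nu$ was arbitrary. By the minimax theorem, there is a random frame whose territory contains any given vertex with probability at most $\theta$.

Let $\mu(v)$ be the probability that the footprint of this random frame contains $v$, so that $\mu([n])\le c$. Apply Lemma 6.1 to each $G_r$ with weight $\mu$ and $p'\triangleq M^2kc^2$. The union $Z'$ of these separators has size at most $k\omega p'\le L$. Define
$$H\triangleq H_0\cup\mathrm{cl}(Z').$$
This is a union of at most $5k^2$ sets given by Lemma 6.4. Hence $H$ is $b$-closed and $|H|\le10k^2L$.

We claim that there are $M$ frames with the following properties:

- **(a)** All their territories miss $H$.
- **(b)** For each $r$, no piece of $G_r-H$ meets the footprints of two of them.

Draw $M$ independent copies of the random frame. Their territories miss $H_0$ by definition. By (6), property (a) thus fails with probability at most
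$$M\,|\mathrm{cl}(Z')|\,\theta\le2M^3k^5\omega^2uc^2/L\le1/2.$$
One footprint meets at most $kc$ pieces of the graphs $G_r-H$, and each piece has $\mu$-weight at most $c/p'$. An independent footprint meets one of these pieces with probability at most $kc^2/p'=M^{-2}$. So (b) fails with probability at most $\binom M2M^{-2}<1/2$. This proves the claim.

**Step 3: extracting bases of independent probes.** Probes within one frame may interfere with each other, so we take only one probe from each frame. Divide the $M$ frames into $m$ *batches* of $k$, and consider the $j$th batch.

By Cramer's rule, each vector in $\mathcal V(H_0)$ is a linear combination of the vectors of any frame, with coefficients at most $\Lambda$ in absolute value. Start from a $k$-tuple that attains $\mathrm{vol}(H_0)$. For $i=1,\dots,k$ in turn, expand its $i$th vector in the $i$th frame of the batch. By multilinearity, this vector can be replaced by a vector of that frame while dividing the absolute determinant by at most $k\Lambda$.

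We obtain one probe from each frame, with absolute determinant at least
$$(k\Lambda)^{-k}\,\mathrm{vol}(H_0)\ge\alpha^2\,\mathrm{vol}(H_0).$$
Let $(E_i,B_i)$, $i\in I\subset[k]$, be the chosen probes that are not dummies. Let $U$ be the $k\times k$ matrix whose $i$th column is the vector of $(E_i,B_i)$ for $i\in I$, and zero otherwise. The chosen dummies are distinct, since the determinant is nonzero. By Cramer's rule again, every $z\in\mathcal V(H_0)$ can be written as
$$z=U\lambda+\rho,\qquad\|\lambda\|_\infty\le\alpha^{-2},\qquad\|\rho\|_\infty\le\alpha^{-2}\eta=\alpha^2. \tag{9}$$

Define
$$S_j\triangleq H\cup\bigcup_{i\in I}B_i,\qquad C_i\triangleq[x_{S_j}]\cap E_i\quad(i\in I),\qquad S\triangleq\bigcup_{j=1}^mS_j.$$
By (a) and (b), $A(E_i)$ is disjoint from $S_j$, so $C_i$ is a subcube. Its order and the size of $S$ are both at most $|H|+Mc\le\ell$.

Let $W$ be the diagonal matrix with entries $W_s\triangleq w_sP_s(x_{S_j})$, whose sum is at most one. Set
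$$Y\triangleq W^{1/2}U,\qquad D\triangleq Y(Y^\top Y+\eta^2\mathrm{Id})^{-1}.$$
Suppose that $w_rP_r(x_S)\ge\alpha$, so that $W_r\ge\alpha$. The $j$th signature for component $r$ is
$$h_j\triangleq W_r^{-1/2}\sum_{i\in I}D_{ri}\mathbf 1_{C_i}.$$
The singular values of $D$ have the form $\sigma/(\sigma^2+\eta^2)\le1/(2\eta)$. Hence $h_j$ has height at most $\alpha^{-5}$.

**Step 4: answering a query.** Let $E$ be a subcube of order at most $u$, and recall that $C_i\subset[x_H]$. If $E\cap[x_H]=\varnothing$, both terms in (2) vanish. Otherwise, deleting the constraints of $E$ on $H$ changes neither term. We may thus assume that $A(E)\cap H=\varnothing$.

At most $ku$ pieces of the graphs $G_s-H$, $s\in[k]$, meet $A(E)$. Let $B\subset H$ be the set of their neighbors in the respective graphs. Since $H$ is $b$-closed, $|B|\le kub$, so $(E,B)$ is a probe. Its territory is the union of these pieces, which misses $H$. By (7),
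$$z\triangleq\big(P_s(E\mid x_H)\big)_{s\in[k]}\in\mathcal V(H_0).$$

Call a batch *clean* if none of its footprints meets these pieces. By (b), each piece spoils at most one batch. So at least $m-ku>m/2$ batches are clean.

Fix a clean batch $j$. In each graph $G_s-H$, the set $A(E)$ and the sets $(A(E_i)\cup B_i)\setminus H$, $i\in I$, occupy pairwise disjoint collections of pieces. The corresponding coordinates are therefore mutually independent under $P_s(\cdot\mid x_H)$. For $i\in I$, it follows that
$$P_s(C_i\cap E)=P_s(x_{S_j})\,P_s(E_i\mid x_{H\cup B_i})\,P_s(E\mid x_H)=P_s(x_{S_j})\,U_{si}\,z_s,$$
where the second equality uses (a) and (7). Let $\zeta\triangleq W^{1/2}z$. Summing over $s$ with weights $w_s$ gives
$$P(C_i\cap E)=(Y^\top\zeta)_i\qquad(i\in I).$$
The other entries of $Y^\top\zeta$ vanish. Hence $P(h_j;E)=W_r^{-1/2}(DY^\top\zeta)_r$.

Finally, let $R\triangleq\mathrm{Id}-DY^\top=\eta^2(YY^\top+\eta^2\mathrm{Id})^{-1}$. The singular value decomposition of $Y$ shows that $\|R\|_{\mathrm{op}}\le1$ and $\|RY\|_{\mathrm{op}}\le\eta/2$. By (9), $\zeta=Y\lambda+W^{1/2}\rho$, so
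$$\|R\zeta\|_2\le\frac\eta2\sqrt k\,\alpha^{-2}+\alpha^2\le2k\alpha^2.$$
Consequently,
$$|P(h_j;E)-z_r|=W_r^{-1/2}|(R\zeta)_r|\le2k\alpha^{3/2}\le2k\alpha.$$
This holds for a majority of the batches, and therefore for the median. ∎

### 6.5 Proof of Proposition 3.3

Apply Theorem 3.2 to $x$, and let $C\triangleq[x_S]$.

Suppose first that $w_rP_r(x_S)\ge\alpha$. Round the coefficients of the signatures for $r$ toward zero to multiples of $\alpha$. This changes each response by at most $k\alpha$. Replacing $P$ by $\widetilde P$ changes it by at most $k\alpha^{-5}\alpha^6=k\alpha$. The median is $1$-Lipschitz in the supremum norm, so one of the oracles in Algorithm 1 is $4k\alpha$-accurate for $P_r(\cdot\mid x_H)$.

This conditional distribution factorizes over $G_r$. By Theorem 2.2 and (3), some $Q_r\in\mathcal Q$ satisfies $\|Q_r-P_r(\cdot\mid x_H)\|\le\beta$. Let $a_r$ be $w_rP_r(x_H)$ rounded down to a multiple of $\beta$. Since $C\subset[x_H]$,
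$$\|(a_rQ_r-w_rP_r)\mathbf 1_C\|\le2\beta.$$

If instead $w_rP_r(x_S)<\alpha$, take $a_r=0$ and any $Q_r\in\mathcal Q$. The same bound holds because $\alpha\le\beta$. Summing over $r$ completes the proof. ∎

### 6.6 Proof of Proposition 3.4

Call $(C,f)$ *accurate* if $\|(f-P)\mathbf 1_C\|\le\gamma$. An accurate pair is kept, because its test sets lie in $C$. In particular, $C_1,\dots,C_s$ cover $[q]^n$.

Let $(C,f)$ be kept and let $(C',f')$ be accurate. Then $|(f-P)(T^\pm)|\le3\gamma$, so
$$\|(f-f')\mathbf 1_{C\cap C'}\|=(f-f')(T^+)-(f-f')(T^-)\le6\gamma+\|(P-f')\mathbf 1_{C'}\|\le7\gamma.$$
Hence $\|(f-P)\mathbf 1_{C\cap C'}\|\le8\gamma$. The subcubes of accurate pairs cover $[q]^n$, and there are at most $J$ of them. So $\|(f-P)\mathbf 1_C\|\le8J\gamma$ for every kept pair. Summing over the $s\le J$ pairs that define $g$ gives the result. ∎

### 6.7 Proof of Theorem 4.1

**Construction.** Let $\Gamma$ be a $k$-colorable graph on $[N]$. Order $\mathcal Y\triangleq[N]\times[k'+1]$ lexicographically, and say that the point $(i,a)$ *belongs to* vertex $i$. Encode $y\in\mathcal Y$ as a ternary string $\phi(y)$ with the following coordinates:

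- For each $p\in\mathcal Y$, the coordinate $c_p$ equals $+$, $0$, or $-$ according as $y>p$, $y=p$, or $y<p$.
- For each pair $p,p'$ that belong to adjacent vertices, the coordinate $e_{pp'}$ equals $\mathbf 1\{y\in\{p,p'\}\}$.

Let $P$ be uniform on $\phi(\mathcal Y)$. It can be sampled from $\Gamma$ alone.

**The distribution is a mixture of $k$ trees.** Fix a proper $k$-coloring, and let $y$ be uniform on the points that belong to one color class. The sequence $(c_p)_{p\in\mathcal Y}$ has the form $+\cdots+\,0\,-\cdots-$. A value $+$ determines the past, and a value $0$ or $-$ determines the future, so this sequence is a Markov chain.

For each coordinate $e_{pp'}$, at most one of $p,p'$ can occur as $y$. So $e_{pp'}$ is a function of $c_p$ or of $c_{p'}$, and it can be attached to the chain as a leaf. Thus each color class gives a tree model, and $P$ is a mixture of them.

**Extracting a coloring.** Run the learner with $\varepsilon=1/(4k'|\mathcal Y|)$. Suppose that it returns $Q=\sum_{r\le k'}a_rQ_r$ with $\mathsf{TV}(P,Q)\le\varepsilon$, where $Q_r$ factorizes over a spanning tree $T_r$. Every $y$ satisfies $Q(\phi(y))\ge1/(2|\mathcal Y|)$, so it can be assigned an index $r$ with $a_rQ_r(\phi(y))\ge2\varepsilon$. Two of the $k'+1$ points of each vertex receive the same index. Use this index as the color of the vertex.

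For distinct $y,y'$ assigned to $r$, let $D(y,y')$ be the set of coordinates where $\phi(y)$ and $\phi(y')$ differ. We claim that it is connected in $T_r$. Otherwise, split it into nonempty sets $D_1,D_2$ with no edge between them. Obtain $z,z'$ from $\phi(y),\phi(y')$ by exchanging their values on $D_1$. Each factor of $Q_r$ misses $D_1$ or $D_2$, so
$$Q_r(z)Q_r(z')=Q_r(\phi(y))Q_r(\phi(y')).$$
Hence $Q(z)\ge2\varepsilon$ or $Q(z')\ge2\varepsilon$. However, $z$ and $z'$ differ from both $\phi(y)$ and $\phi(y')$, and they have $c_p\ne0$ for every $p\notin\{y,y'\}$. Neither lies in $\phi(\mathcal Y)$, which contradicts $\mathsf{TV}(P,Q)\le\varepsilon$.

**The coloring is proper.** Suppose that adjacent vertices $i<j$ both have color $r$. Then there are points $p_1<p_2<p_3<p_4$ assigned to $r$, the first two belonging to $i$ and the last two to $j$. The six sets $D(p_a,p_b)$ are subtrees of $T_r$. They intersect pairwise, because:

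- all except $D(p_3,p_4)$ contain $c_{p_2}$;
- all except $D(p_1,p_2)$ contain $c_{p_3}$;
- these two exceptions both contain $e_{p_1p_3}$.

Pairwise intersecting subtrees of a tree have a common vertex [Gol04]. That coordinate takes four distinct values at $p_1,\dots,p_4$, which is impossible on a ternary alphabet.

We have found a proper $k'$-coloring with probability at least $2/3$. A coloring can be checked efficiently, so for $k'=k$ this places the NP-complete problem of $k$-colorability in $\mathsf{RP}$. ∎
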